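# A Weyl law for the mean dimension of Yang–Mills dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an infinite amenable Galois covering of a closed oriented Riemannian four-manifold $N$. We prove that the anti-self-dual $SU(2)$ connections on $X$ with curvature bounded by $d$ form a dynamical system of mean dimension $(\pi^{-2}\operatorname{vol}N+o(1))d^2$. No assumption is made on the metric or the topology. This covers every cylinder $\mathbb R\times Y$, and on $\mathbb R^4$ it gives the exact value $d^2/\pi^2$. The lower bound rests on a new existence theorem: every closed oriented Riemannian four-manifold carries instantons whose curvature has almost constant norm.

## 1. Introduction

All connections have structure group $SU(2)$, which we identify with the unit quaternions. We use the norms $|\xi|^2=-\operatorname{tr}\xi^2$ on $\mathfrak{su}(2)$ and $|F|^2=\sum_{i<j}|F_{ij}|^2$. An anti-self-dual (ASD) connection on a closed manifold then has $c_2=\frac1{8\pi^2}\int|F|^2$.

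Let $N$ be a closed connected oriented Riemannian four-manifold. Let $X\to N$ be a connected Galois covering with infinite amenable deck group $\Gamma$. Put
$$\mathcal M_d(X)=\{\text{ASD connections on }X\text{ with }|F_A|\le d\text{ everywhere}\}/\text{isomorphism},$$
with the topology of smooth convergence on compact sets. This is a compact metrizable $\Gamma$-space. Its mean dimension $\operatorname{mdim}(\mathcal M_d(X):\Gamma)$ counts the parameters of a solution per fundamental domain. Gromov [Gr] introduced this invariant and proposed computing it for solution spaces of geometric equations.

### Previous results

Estimates for infinite connected sums of spheres appear in [T0]. Sharp results were known only for the round cylinder $\mathbb R\times S^3$.

* Matsuo and Tsukamoto [MT1] proved that the mean dimension is finite and tends to infinity with $d$. They also outlined the upper bound $\operatorname{vol}(S^3)d^2/\pi^2$.
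* Tsukamoto [T1] proved the upper bound $8\rho$, where $\rho$ is the maximal energy density. This implies the bound outlined in [MT1].
* Let $\mathcal M_d^{\rm op}$ be defined using the operator norm of $F$. Together, [MT2] and [T1] give $\operatorname{mdim}\mathcal M_d^{\rm op}=8\rho(d)$ for all but countably many $d$. They do not determine the growth of $\rho(d)$.

These proofs use the positive curvature of the round cylinder. For Brody curves there is an analogous formula [T2], refined in [T3], again in terms of an energy density whose value is not determined. On closed four-manifolds, Taubes [Ta1] proved that instantons exist, and Donaldson [D1] proved a Runge theorem. Their gluing constructions use concentrated instantons and do not give sharp pointwise curvature bounds.

### New results

**Theorem A (Weyl law).** For every $X\to N$ as above,
$$\lim_{d\to\infty}\frac{\operatorname{mdim}(\mathcal M_d(X):\Gamma)}{d^2}=\frac{\operatorname{vol}N}{\pi^2}.$$
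In particular, $\operatorname{mdim}(\mathcal M_d(\mathbb R\times Y):\mathbb R)\sim\operatorname{vol}(Y)d^2/\pi^2$ for every closed connected oriented Riemannian three-manifold $Y$. On Euclidean space, for every $d>0$,
$$\operatorname{mdim}(\mathcal M_d(\mathbb R^4):\mathbb R^4)=\frac{d^2}{\pi^2}.$$

Fix a bounded Borel fundamental domain $D\subset X$. Fix finite sets $\Gamma_n\subset\Gamma$ with $\#(\Gamma_n\gamma\,\triangle\,\Gamma_n)=o(\#\Gamma_n)$ for each $\gamma$, and put $\Omega_n=\Gamma_nD$. For a nonempty closed invariant set $Z\subset\mathcal M_d(X)$, define
$$\rho(Z)=\limsup_{n\to\infty}\ \sup_{A\in Z}\ \frac1{8\pi^2\#\Gamma_n}\int_{\Omega_n}|F_A|^2 .$$
Write $\nu(N)=\frac32(\text{Euler characteristic}+\text{signature})$. Let $\mathcal R=\frac13\mathrm{Scal}-2W^+$ be the Weitzenböck operator on $\Lambda^+$.

**Theorem B (index bound).** There is a constant $\beta(X)\ge0$, independent of $d$ and $Z$, such that
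$$\operatorname{mdim}(Z:\Gamma)\le 8\rho(Z)-\nu(N)+\beta(X).$$
If $\mathcal R\ge0$, then $\beta(X)=0$.

**Theorem C (instantons of almost constant curvature norm).** For every $N$ and $\varepsilon>0$ there is $c>0$ with the following property. For all sufficiently large $d$, there is an ASD connection $A$ on $N$ with
$$\max_N|F_A|<d,\qquad \int_N|F_A|^2\ge(1-\varepsilon)\,d^2\operatorname{vol}N .$$
Moreover, on every covering of $N$, all compactly supported sections $u$ of the adjoint bundle satisfy $\int|\nabla_Au|^2\ge cd\int|u|^2$.

Thus the trivial inequality $8\pi^2c_2\le\|F\|_\infty^2\operatorname{vol}N$ is asymptotically sharp for instantons on every $N$.

The case $X=\mathbb R\times S^3$, $Z=\mathcal M_d^{\rm op}$ of Theorem B is the main theorem of [T1]; Lemma 2.4 there identifies the two definitions of $\rho$. Since $\mathcal M_d\subset\mathcal M_d^{\rm op}\subset\mathcal M_{\sqrt3d}$, Theorem A also shows that the mean dimension studied in [T1] has order exactly $d^2$. We do not determine the leading constant for the operator norm, nor a rate of convergence in Theorem A.

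### Method

As in [T1], the upper bound goes through metric mean dimension. We replace instanton approximation by an induction on scales, in the spirit of Yomdin's method in entropy theory. At each scale the number of parameters is bounded by a heat trace, so reducible and obstructed connections need no separate treatment.

The lower bound deforms a periodic connection, as in [MT1], and uses Atiyah's $L^2$-index theorem. For algebraic actions, the corresponding link with von Neumann dimension is due to Li and Liang [LL]. Both of our dimension counts use Landau's concentration argument [La].

For Theorem C we start with an abelian field that is almost ASD, has almost constant norm, and fades out near a fine network of thin tubes. Sparse weak defects make it irreducible. A gas of small instantons fills the tubes, where the weak field leaves room under the curvature bound. We then correct the result to an exact solution.

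## 2. Preliminaries

In Sections 2–4 we rescale the metric so that $N$ has injectivity radius greater than $10$. For a bounded set $\Omega\subset X$, write $|\Omega|$ for its volume and $\Omega^R$ for its closed $R$-neighbourhood. For each fixed $R$,
$$|\Omega_n^R\setminus\Omega_n|=o(\#\Gamma_n).\tag{2.1}$$

### Mean dimension

For a compact metric $\Gamma$-space $Z$, put $\operatorname{dist}_n(A,B)=\max_{\gamma\in\Gamma_n}\operatorname{dist}(\gamma^*A,\gamma^*B)$. Let $\operatorname{Widim}_\varepsilon$ be the least dimension of a polyhedron to which the space maps continuously with fibres of diameter at most $\varepsilon$. Then
$$\operatorname{mdim}(Z:\Gamma)=\lim_{\varepsilon\to0}\lim_{n\to\infty}\frac{\operatorname{Widim}_\varepsilon(Z,\operatorname{dist}_n)}{\#\Gamma_n}.$$
This is independent of the metric and monotone under equivariant embeddings. For an $\mathbb R^m$-action, restriction to a lattice multiplies it by the covolume. We also use two standard facts.

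* The unit ball of an $m$-dimensional normed space has $\operatorname{Widim}_{1/2}=m$ [Gr].
* If $\mathcal N_n(\varepsilon)$ is the least number of sets of $\operatorname{dist}_n$-diameter at most $\varepsilon$ covering $Z$, then [LW, Li]
$$\operatorname{mdim}(Z:\Gamma)\le\liminf_{\varepsilon\to0}\frac1{|\log\varepsilon|}\limsup_{n\to\infty}\frac{\log\mathcal N_n(\varepsilon)}{\#\Gamma_n}.\tag{2.2}$$

Fix $o\in X$. On $\mathcal M_d$ we use the compatible metric
$$\operatorname{dist}(A,B)=\sum_{j\ge1}2^{-j}\min\Big\{1,\ \inf_g\sup_{B(o,j)}|g(A)-B|\Big\},$$
where $g$ ranges over bundle isomorphisms over $B(o,j)$.

### The linearized operator

Our convention is $g(A+a)=A+gag^{-1}-(d_Ag)g^{-1}$. For an ASD connection $A$, put
$$\mathcal D=(d_A^*,\sqrt2\,d_A^+),\qquad\Delta_1=\mathcal D^*\mathcal D=d_Ad_A^*+2d_A^*d_A^+ .$$
Then $\mathcal D\mathcal D^*=\Delta_0\oplus\Delta_+$, where $\Delta_0=\nabla_A^*\nabla_A$ and $\Delta_+=\nabla_A^*\nabla_A+\mathcal R$.

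Uhlenbeck's gauge theorem and elliptic regularity give $|\nabla_A^jF_A|\le C_j(N,d)$ on $\mathcal M_d$; see [DK]. So in radial gauges on balls of radius $2$, all derivatives of connection matrices and transition functions are uniformly bounded. Sobolev and elliptic estimates are therefore uniform in $A\in\mathcal M_d$.

We define Sobolev norms using $\nabla_A$, and set
$$\|w\|_{m,\Omega}=\sup_{x\in\Omega}\|w\|_{H^m(B(x,1))}.$$
For $m\ge3$, multiplication is bounded in this norm, and the norm controls $\sup_\Omega|w|$. Fix a maximal $\frac12$-separated set $\{x_i\}\subset X$. Fix a partition of unity $\chi_i$, with bounded derivatives, subordinate to the balls $B_i=B(x_i,1)$.

**Lemma 2.1.** Let $A\in\mathcal M_d$, and let $\mathcal K_M$ be the set of adjoint-valued one-forms with $\|w\|^2_{H^{10}(X)}\le M$. There is $C=C(N,d)$ such that:

(a) $\mathcal K_M$ can be partitioned into at most $\exp C(M+|\Omega^3|)$ sets of $\|\cdot\|_{3,\Omega}$-diameter at most $1$.

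(b) Every compact subset of $\mathcal K_M$ maps continuously to a polyhedron of dimension at most $CM$, with fibres of $L^\infty(X)$-diameter at most $1/4$.

*Proof.* Expand the components of $\chi_iw$ in real Fourier series, using normal coordinates and radial gauges. Multiply each coefficient of frequency $\xi\in\mathbb Z^4$ by $C'(1+|\xi|)^8$. Call the resulting numbers $y_{i\xi}$, suppressing a finite component index. Since $\sum(1+|\xi|)^{-5}<\infty$, a suitable $C'$ gives
$$\max\{\|w\|_{3,\Omega},\ \sup_\Omega|w|\}\le\tfrac12\sup\{|y_{i\xi}|:B_i\cap\Omega^1\ne\emptyset\},\qquad\sum_{i,\xi}(1+|\xi|)^2y_{i\xi}^2\le CM .$$

For (a), round the relevant $y_{i\xi}$ towards zero to integers. At most $C|\Omega^3|$ indices $i$ occur. The number of resulting integer vectors is at most
$$e^{CM}\prod_{i,\xi}\sum_{m\in\mathbb Z}e^{-(1+|\xi|)^2m^2}\le e^{C(M+|\Omega^3|)}.$$

For (b), apply $y\mapsto\operatorname{sign}(y)(|y|-\frac14)_+$ to each coordinate; compare [Go]. At most $16CM$ coordinates of any image point are nonzero. By compactness, only finitely many coordinates are ever nonzero. So the image is a bounded subset of a finite union of coordinate subspaces of dimension at most $16CM$. ∎

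## 3. Proof of Theorem B

For $A\in Z$, let $\mathcal U(A,r,\Omega)$ be the set of $B\in Z$ that are isomorphic, over a neighbourhood of $\Omega^1$, to some $A+a$ with $\|a\|_{3,\Omega}\le r$. Put
$$H_t(\Omega)=\sup_{A\in Z}\int_\Omega\operatorname{tr}e^{-t\Delta_1}(x,x).$$

**Lemma 3.1.** For each $r>0$ and each bounded $\Omega$, the space $Z$ is covered by at most $\exp(C(r)|\Omega^4|)$ sets $\mathcal U(A,r,\Omega)$.

*Proof.* Consider the balls $B_i$ meeting $\Omega^2$. For each $A\in Z$, record its connection matrices and transition functions in radial gauges on these balls, to accuracy $\eta$ in $C^4$. By Arzelà–Ascoli there are at most $\exp(C(\eta)|\Omega^4|)$ records.

Suppose $A$ and $B$ have the same record. The gauges give local isomorphisms $g_i$ with $g_i(B)-A=O(\eta)$ and $g_i-g_j=O(\eta)$ in $C^4$. Regard the $g_i$ as maps of quaternionic line bundles, and put
$$g=\sum\chi_ig_i\Big/\Big|\sum\chi_ig_i\Big|.$$
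This is an isomorphism near $\Omega^1$, with $g-g_i=O(\eta)$ in $C^4$. Hence $\|g(B)-A\|_{3,\Omega}\le C\eta$. Take $\eta$ small. ∎

The next lemma is the inductive step. It is essential that $C_1$ does not depend on $\delta$.

**Lemma 3.2.** There is $C_1=C_1(N,d)$ with the following property. Given $t,\theta>0$ and $0<\delta<1$, there are $L,r_0>0$ such that, for all $A\in Z$, $r\le r_0$ and bounded $\Omega$, the set $\mathcal U(A,r,\Omega^{3L})$ is covered by at most
$$(3/\delta)^{(1+\theta)H_t(\Omega^{3L})}\exp(C_1|\Omega^{3L}|)$$
sets $\mathcal U(A',C_1\delta r,\Omega)$ with $A'\in Z$.

*Proof.* Constants $C$ depend only on $N$ and $d$. Constants $C_L$ may also depend on $L$.

Fix an even Schwartz function $0\le\psi\le1$ with $\psi(0)=1$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. For $L\ge10$ and $\Delta\in\{\Delta_0,\Delta_1\}$, define
$$P=\psi(L\sqrt\Delta),\qquad G=\frac{1-\psi(L\sqrt\Delta)}{\Delta}.$$
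Both $\psi(Lx)$ and $(1-\psi(Lx))/x^2$ are even, integrable, and entire of exponential type at most $L$. By Paley–Wiener and finite propagation speed [CGT], the kernels of $P$ and $G$ are supported within distance $L$ of the diagonal. The operator $P$ is smoothing, and $G:H^2\to H^4$ has norm at most $C_L$. On $L^2$, the spectral theorem gives
$$\|P\|\le1,\qquad\|\Delta^5P\|\le CL^{-10},\qquad\|(1-e^{-t\Delta/2})P\|\le CtL^{-2}.\tag{3.1}$$
Put $\Omega'=\Omega^{L+2}$, $\Omega''=\Omega^{3L}$ and $T=P1_{\Omega'}$.

*Linearization.* Represent each $B\in\mathcal U(A,r,\Omega'')$ as $A+a$ with $\|a\|_{3,\Omega''}\le r$. The ASD equation is $d_A^+a=-(a\wedge a)^+$. Since $1=P+G\Delta_1$ and $\Delta_1d_A=d_A\Delta_0$, on $\Omega^2$ we have
$$a=Ta+d_Au-2Gd_A^*(a\wedge a)^+,\qquad u=Gd_A^*a .$$
Here $\|u\|_{4,\Omega}+\|Ta\|_{3,\Omega}\le C_Lr$. For small $r$, it follows that
$$e^u(A+a)=A+Ta+b,\qquad\|b\|_{3,\Omega}\le C_Lr^2.\tag{3.2}$$

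*Large singular values.* The operator $T$ is compact. Let $V$ be the span of the eigenvectors of $T^*T$ with eigenvalue greater than $\delta^2$. Every $w\in TV$ is supported in $\Omega''$, and has the form $Tv$ with $\|v\|\le\delta^{-1}\|w\|$. For large $L$, (3.1) gives
$$\|1_{\Omega''}e^{-t\Delta_1/2}w\|\ge(1-CtL^{-2}\delta^{-1})\|w\|\ge(1+\theta)^{-1/2}\|w\|.$$
Summing over an orthonormal basis of $TV$, we obtain
$$\dim V\le(1+\theta)\|1_{\Omega''}e^{-t\Delta_1/2}\|_{\rm HS}^2\le(1+\theta)H_t(\Omega'').$$

*Counting.* We have $\|1_{\Omega'}a\|_{L^2}\le r_1:=Cr|\Omega''|^{1/2}$. Partition the $r_1$-ball of $V$ into at most $(3/\delta)^{\dim V}$ sets of diameter at most $2\delta r_1$. Classify $a$ by the set containing the orthogonal projection of $1_{\Omega'}a$ to $V$.

If $a$ and $a'$ are in the same class, then $\|T(a-a')\|_{L^2}\le4\delta r_1$. For large $L$, we also have $\|\Delta_1^5T(a-a')\|_{L^2}\le\delta r_1$. Hence
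$$\|T(a-a')\|_{H^{10}}\le C\delta r|\Omega''|^{1/2}.$$
By Lemma 2.1(a), each class splits into at most $e^{C|\Omega''|}$ subclasses on which $\|T(a-a')\|_{3,\Omega}\le\delta r$.

Choose $r_0$ so small that $\|b\|_{3,\Omega}\le\delta r$ and $\|Ta+b\|_{3,\Omega}\le1$ in (3.2). The representatives (3.2) of a subclass then differ by at most $3\delta r$. The norms $\|\cdot\|_{3,\Omega}$ defined by these representatives and by $A$ agree up to a factor $C$. Take any member of each subclass as $A'$. ∎

Choose $\kappa\ge0$ minimal with $\mathcal R\ge-\kappa$, and let $p_t$ be the scalar heat kernel of $X$.

**Lemma 3.3.** For every $t>0$,
$$h_t:=\limsup_n\frac{H_t(\Omega_n)}{\#\Gamma_n}\le8\rho(Z)-\nu(N)+(3+9e^{\kappa t})\int_Dp_t(x,x).$$

*Proof.* We follow Roe's heat-kernel argument [R]. The operator $\mathcal D$ is a twisted Dirac operator [AHS]. Let $\mathbf D$ be the odd self-adjoint operator with blocks $\mathcal D$ and $\mathcal D^*$, and put
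$$s_t(x)=\operatorname{tr}e^{-t\Delta_1}(x,x)-\operatorname{tr}e^{-t\Delta_0}(x,x)-\operatorname{tr}e^{-t\Delta_+}(x,x).$$
By the local index theorem [BGV], $s_t\to\pi^{-2}|F_A|^2+e$ as $t\to0$. Here $e$ depends only on the metric, and $\int_De=-\nu(N)$. The convergence is uniform in $x$ and $A$, because all derivatives of the curvature are uniformly bounded.

Take $\chi$ equal to $1$ on $\Omega_n$ and supported in $\Omega_n^1$, with $0\le\chi\le1$ and $|\mathrm d\chi|\le2$. Supertraces vanish on supercommutators, so
$$\frac{\partial}{\partial t}\int\chi s_t=\tfrac12\operatorname{Str}\big([\mathbf D,\chi]\mathbf De^{-t\mathbf D^2}\big).$$
The right side is $O(|\Omega_n^1\setminus\Omega_n|)$, uniformly in $A$ and for $t$ in compact subsets of $(0,\infty)$. Integrate from $t'$ to $t$, let $n\to\infty$, and then let $t'\to0$. This gives
$$\sup_{A\in Z}\Big|\int_{\Omega_n}\big(s_t-\pi^{-2}|F_A|^2-e\big)\Big|=o(\#\Gamma_n).$$
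Finally, semigroup domination [HSU] gives $\operatorname{tr}e^{-t\Delta_0}(x,x)\le3p_t(x,x)$ and $\operatorname{tr}e^{-t\Delta_+}(x,x)\le9e^{\kappa t}p_t(x,x)$. ∎

*Proof of Theorem B.* Fix $t,\theta,\delta$ with $C_1\delta<1$. Given $\varepsilon>0$, there are $R$ and
$$j=\frac{|\log\varepsilon|}{|\log(C_1\delta)|}+O(1),$$
both independent of $n$, such that every set $\mathcal U(A,(C_1\delta)^jr_0,\Omega_n^R)$ has $\operatorname{dist}_n$-diameter at most $\varepsilon$.

Apply Lemma 3.1 on $\Omega_n^{R+3Lj}$, and then apply Lemma 3.2 $j$ times. With $R'=R+3Lj+4$, we get
$$\log\mathcal N_n(\varepsilon)\le C(r_0)|\Omega_n^{R'}|+j\Big((1+\theta)H_t(\Omega_n^{R'})\log\frac3\delta+C_1|\Omega_n^{R'}|\Big).$$
The heat kernel at time $t$ is uniformly bounded. So (2.1) and (2.2) give
$$\operatorname{mdim}(Z:\Gamma)\le\frac{(1+\theta)h_t\log(3/\delta)+C_1\operatorname{vol}N}{|\log(C_1\delta)|}.$$
Let $\delta\to0$ and $\theta\to0$. Lemma 3.3 gives the theorem, with
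$$\beta(X)=\inf_{t>0}\,(3+9e^{\kappa t})\int_Dp_t(x,x).$$
Since $X$ is complete and has infinite volume, it has no nonzero $L^2$ harmonic functions. Therefore $p_t(x,x)$ decreases to $0$ as $t\to\infty$, and $\beta(X)=0$ when $\kappa=0$. ∎

## 4. The lower bound from a periodic instanton

**Proposition 4.1.** There is $\lambda_0=\lambda_0(N)$ with the following property. Let $A$ be an ASD connection on $N$ with $\max|F_A|<d$. Suppose that its pull-back to $X$ satisfies $\Delta_0\ge\lambda_0$ on $L^2$. Then
$$\operatorname{mdim}(\mathcal M_d(X):\Gamma)\ge8c_2(A)-\nu(N).$$

*Proof.* Write $\|\cdot\|_m=\|\cdot\|_{m,X}$, and let $H^m_{\rm ul}$ be the corresponding Banach space.

*Step 1: a bounded right inverse.* By volume comparison, there is $b=b(N)$ such that the functions $w_x=e^{-b\operatorname{dist}(x,\cdot)}$ are uniformly bounded in $L^2(X)$.

Embed $\Lambda^+N$ isometrically in a trivial bundle. The components $\phi_\alpha$ of an adjoint-valued self-dual form satisfy $\sum|\nabla\phi_\alpha|^2\le2|\nabla\phi|^2+C(N)|\phi|^2$. So we can choose $\lambda_0(N)$ to ensure $\mathcal D\mathcal D^*\ge b^2+1$.

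For $\phi\in H^2_{\rm ul}$, integration by parts gives
$$\langle\mathcal D\mathcal D^*\phi,w_x^2\phi\rangle=\|\mathcal D^*(w_x\phi)\|^2-\big\||\mathrm dw_x|\phi\big\|^2\ge\|w_x\phi\|^2.$$
Thus
$$\|w_x\phi\|_{L^2}\le\|w_x\mathcal D\mathcal D^*\phi\|_{L^2}.\tag{4.1}$$
With local elliptic estimates, this shows that $\mathcal D\mathcal D^*:H^{m+2}_{\rm ul}\to H^m_{\rm ul}$ is an isomorphism. For surjectivity, solve in $L^2$ with truncated right sides and pass to the limit.

Hence $Q=\mathcal D^*(\mathcal D\mathcal D^*)^{-1}:H^m_{\rm ul}\to H^{m+1}_{\rm ul}$ is bounded. By (4.1), it preserves local convergence of bounded sequences. From now on constants may depend on $A$.

*Step 2: an equivariant embedding.* Let $\mathcal B=\{v:\mathcal Dv=0,\ \|v\|_4\le r\}$, with the topology of smooth convergence on compact sets. This is a compact $\Gamma$-space. For small $r$ and $v\in\mathcal B$, the contraction principle gives a unique solution of
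$$a=v-Q\big(0,\sqrt2(a\wedge a)^+\big),\qquad\|a\|_4\le2r.$$
It satisfies $d_A^*a=0$ and $F^+_{A+a}=0$, so it is smooth. Since $H^4_{\rm ul}\subset C^1$, we have $A+a\in\mathcal M_d$ for small $r$. The map $v\mapsto a$ is injective and equivariant. It is continuous by local elliptic compactness and uniqueness.

Suppose that $g(A+a)=A+a'$ for two such solutions. Then $d_Ag=ga-a'g$, so $g\in H^5_{\rm ul}$ by bootstrapping. Split $g=g_0+u$ into real and imaginary quaternionic parts. We get
$$\mathrm dg_0=\operatorname{Re}(ua-a'u),\qquad d_Au=g_0(a-a')+\operatorname{Im}(ua-a'u).$$
Apply $d_A^*$ to the second equation, and use the first together with $d_A^*(a-a')=0$. This gives $\|u\|_5\le C\|\Delta_0u\|_3\le Cr\|u\|_4$. For small $r$ we conclude that $u=0$, so $g=\pm1$ and $a=a'$. Therefore $\mathcal B$ embeds equivariantly in $\mathcal M_d$.

*Step 3: the mean dimension of $\mathcal B$.* Let $\Pi=1-Q\mathcal D$ be the orthogonal projection onto the $L^2$ kernel of $\mathcal D$. The $L^2$ cokernel vanishes, so Atiyah's $L^2$-index theorem [A] gives
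$$\int_D\operatorname{tr}\Pi(x,x)=I:=8c_2(A)-\nu(N).$$
We have $\Pi=\Pi\,\psi(\sqrt{\Delta_1})$, with $\psi$ as in Lemma 3.2. So Step 1 gives $\|\Pi f\|_4\le C_2\|f\|_{L^\infty}$ for compactly supported $f$.

The operator $T_n=\Pi1_{\Omega_n}\Pi$ has spectrum in $[0,1]$ and trace $I\#\Gamma_n$. Moreover,
$$\operatorname{tr}(T_n-T_n^2)=\int_{\Omega_n}\int_{X\setminus\Omega_n}|\Pi(x,y)|^2=o(\#\Gamma_n),$$
by (2.1), $\Gamma$-invariance, and the finiteness of $\int_D\int_X|\Pi|^2$. Fix $0<\theta<\frac12$, and let $V_n$ be the span of the eigenvectors of $T_n$ with eigenvalue at least $1-\theta$. Then
$$\dim V_n\ge(I-o(1))\#\Gamma_n,\qquad\int_{X\setminus\Omega_n}|v|^2\le2\theta\int_{\Omega_n}|v|^2\quad(v\in V_n).$$

Give $V_n$ the norm $\sup_{\Omega_n}|v|$. For $v$ in its unit ball, write $v=v'+v''$, where $v'=\Pi(1_{\Omega_n}v)$ and $v''=\Pi(1_{X\setminus\Omega_n}v)$. Then $rv'/C_2\in\mathcal B$, and
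$$\|v''\|_{H^{10}}^2\le C\|v''\|_{L^2}^2\le C\theta\#\Gamma_n .$$

Fix a metric on $\mathcal B$. Choose $\varepsilon$, independent of $n$, such that points at $\operatorname{dist}_n$-distance at most $\varepsilon$ differ by at most $r/(4C_2)$ on $\Omega_n$. Apply a map realizing $\operatorname{Widim}_\varepsilon(\mathcal B,\operatorname{dist}_n)$ to $rv'/C_2$, and apply Lemma 2.1(b) to $v''$. The product map on the unit ball of $V_n$ has fibres of diameter at most $\frac12$. Hence
$$\dim V_n\le\operatorname{Widim}_\varepsilon(\mathcal B,\operatorname{dist}_n)+C\theta\#\Gamma_n.$$
Divide by $\#\Gamma_n$, let $n\to\infty$, and then let $\theta\to0$. ∎

## 5. From abelian fields to instantons

We call a connection *irreducible on a ball* if its adjoint bundle has no nonzero parallel section there.

### 5.1. Two models on $\mathbb R^4$

**A weak defect in a constant field.** Instantons in a constant background go back to Minkowski [Mi]. We verify directly what we need. Write
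$$\operatorname{Im}(\bar x\,\mathrm dx)=\theta_1\mathbf i+\theta_2\mathbf j+\theta_3\mathbf k,\qquad q=|x|^2.$$
The forms $\mathrm d\theta_a$ are a constant basis of $\Lambda^-$; for example, $\mathrm d\theta_1=2(\mathrm dx_{01}-\mathrm dx_{23})$.

The connection $f_1(q)\theta_1\mathbf i+f_2(q)\theta_2\mathbf j+f_3(q)\theta_3\mathbf k$ is invariant under left multiplication of $x$ by unit quaternions. On the positive real axis, the $\mathbf i$-component of its curvature is
$$f_1\,\mathrm d\theta_1+2q\,(f_1'\,\mathrm dx_{01}+f_2f_3\,\mathrm dx_{23}).$$
So it is ASD if $f_1'=-f_2f_3$ and the two cyclic permutations of this equation hold. For $b\ge1$, a solution is
$$f_1=\coth(q+b),\qquad f_2=f_3=1/\sinh(q+b).$$

Let $E_b$ be the pull-back of this connection by $x\mapsto x/2$. Its limit $E_\infty$ is abelian, with constant curvature of norm $1$. The difference $E_b-E_\infty$ and each of its covariant derivatives are $O(e^{-b}e^{-|x|})$. For finite $b$, the components of $F_{E_b}(0)$ span $\mathfrak{su}(2)$. Hence $E_b$ is irreducible on the unit ball.

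**A rapidly decaying instanton.** There is an ASD connection $J$ on $\mathbb R^4$, irreducible on the unit ball, with a gauge on $|x|\ge1$ in which
$$|\partial^mJ|\le C_m|x|^{-4-m}.\tag{5.1}$$

To construct it, take the 't Hooft instanton on $S^4$ associated with $f=1+\sum_p|x-p|^{-2}$, where $p$ runs over the eight points $\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k$. Away from the poles it is a half-spin connection of the scalar-flat metric $f^2g_{\rm Euc}$, and its curvature is the trace-free Ricci tensor [AHS, JNR]. Signed permutations of the coordinates act irreducibly on the tangent space at $0$, so this tensor vanishes at $0$.

In radial gauge at $0$, the connection is therefore $O(|x|^2)$. Pulling back by the orientation-preserving conformal map $x\mapsto x^{-1}$ gives (5.1). The result is not flat. It is irreducible, because an abelian reduction would give a nonzero $L^2$ harmonic form on $\mathbb R^4$. So it is irreducible on some ball, which we rescale to the unit ball.

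### 5.2. The correction theorem

**Proposition 5.1.** For each $0<\varepsilon<1$ there are $K\ge2$ and $\eta>0$, depending only on $\varepsilon$, with the following property.

Let $(N,g)$ be a closed oriented Riemannian four-manifold, and let $U\subset N$ be a compact smooth domain. Let $\omega$ be a closed two-form on $U$ with $|\omega^+|\le\eta$ and $\big||\omega|-1\big|\le\eta$. Then, for all sufficiently large real $k$, there is an ASD connection $A'$ on $N$ such that, in the metric $kg$:

1. $|F_{A'}|\le K$ everywhere.
2. $\big||F_{A'}|-1\big|\le\varepsilon$ at all points at distance at least $5$ from $N\setminus U$.
3. On every covering of $N$, compactly supported adjoint sections satisfy $\int|u|^2\le K\int|\nabla_{A'}u|^2$.

*Proof.* Fix $b$ with $\big||F_{E_b}|-1\big|\le\varepsilon/4$. We then choose, in this order, a small $\tau$, a large $R$, small $s$ and $\eta$, and a large $k$. Only the threshold for $k$ depends on $(N,g,U,\omega)$. Constants $c,C$ depend only on $b$ and on the number of derivatives taken. The symbol $o(1)$ refers to $k\to\infty$.

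We work in the metric $kg$. Balls of any fixed radius become Euclidean as $k\to\infty$. Fix a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ near $[2,\infty)$.

*Step 1: the abelian connection.* Integral classes form a lattice in $H^2(U;\mathbb R)$. So there are closed forms $\zeta_k$, bounded in $C^\infty(U,g)$, such that $(k\omega+\zeta_k)\mathbf i/\sqrt2$ is the curvature of a $U(1)$ connection on $U$. Let $A_0$ be the induced $SU(2)$ connection. Then $|F_{A_0}^+|$ and $\big||F_{A_0}|-1\big|$ are at most $\eta+o(1)$. All covariant derivatives of $F_{A_0}$ are $o(1)$.

*Step 2: cutting off at $\partial U$.* We construct a unit section of the associated quaternionic line bundle over $\partial U$, with universally bounded covariant derivatives. We use a colouring argument as in [D2].

Cover $\partial U$ by unit balls. Colour them with a universally bounded number of colours, so that doubled balls of the same colour are disjoint. Start with the zero section and $\epsilon_0=1$. At stage $l$, for each ball $B$ of colour $l$, add $\chi(|x|)v_B$, where $v_B\in\mathbb R^4$ is constant in radial gauge and $|v_B|\le\epsilon_{l-1}/2$.

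The previous section has bounded derivative, and $B$ is three-dimensional. So the $\epsilon_l$-neighbourhood of the image of $B$ in $\mathbb R^4$ has volume at most $C\epsilon_l$. With $\epsilon_l=c\epsilon_{l-1}^4\le\epsilon_{l-1}/2$, we can choose $v_B$ so that the new section has norm at least $\epsilon_l$ on $B$. It also has norm at least $\epsilon_l$ on all balls of earlier colours. Normalize the final section.

This trivializes the bundle over $\partial U$. Extend the trivialization over the unit collar inside $U$ by parallel transport along normal geodesics. The connection matrix and its derivatives are then universally bounded. Multiply the matrix by a cutoff that vanishes near $\partial U$ and equals $1$ near the other end of the collar. Extend by the trivial connection outside $U$. The resulting connection on $N$ satisfies $|\nabla^mF|\le C$.

*Step 3: inserting defects.* Choose a maximal $10R$-separated set $\{z_i\}$ among the points at distance at least $10R$ from $N\setminus U$. For large $k$, the balls $B(z_i,30R)$ cover $U$.

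The group $SO(4)$ acts transitively on the unit sphere of $\Lambda^-$. So in suitable oriented normal coordinates and radial gauge on $B(z_i,2R)$, the connection differs from $E_\infty$ by at most $C(R)\eta+o(1)$ in $C^5$. Add $\chi(|x|/R)(E_b-E_\infty)$.

Choose $\eta\le e^{-R}$ small enough in terms of $R$. For large $k$, the new connection differs from $E_b$ on this ball by $O(e^{-R})$, together with five covariant derivatives.

*Step 4: inserting a gas of instantons.* Choose a maximal $10s$-separated set $\{y_j\}$ in the closed $2$-neighbourhood of $N\setminus U$. Put
$$W=\bigcup_jB(y_j,10s),\qquad\lambda=s^{5/3}.$$
The set $W$ contains that $2$-neighbourhood and lies in the $3$-neighbourhood. It is disjoint from the balls $B(z_i,2R)$.

In radial gauge on $B(y_j,4s)$, the connection matrix $a$ satisfies $|\partial^ma|\le Cs^{1-m}$. Replace it by $(1-\chi(|x|/2s))a$. This satisfies the same bounds and vanishes on $B(y_j,2s)$.

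Let $J_\lambda$ be $J$ shrunk by the factor $\lambda$. Insert $J_\lambda$ on $B(y_j,s)$. On the annulus $s\le|x|\le2s$, use $\chi(|x|/s)J_\lambda$ in the gauge (5.1). Its $m$-th derivatives there are $O(\lambda^3s^{-4-m})=O(s^{1-m})$. So the curvature stays bounded outside the balls $B(y_j,s)$. Inside them the connection is ASD for the Euclidean metric, so $F^+=o(1)$.

Call the resulting connection $A$. Put $S=1$ on $W$ and $S=e^{-R}$ off $W$. Put $\varrho(x)=\min\{1,\lambda+\operatorname{dist}(x,W)\}$, which is $1$-Lipschitz. We have shown that
$$|F_A^+|\le CS,\qquad|\nabla_A^mF_A|\le C\varrho^{-2-m}\ \ (m\le4),\qquad\big||F_A|-1\big|\le\varepsilon/2\ \text{ off }W.\tag{5.2}$$

*Step 5: a Poincaré inequality.* Consider the concentric balls $B_r\subset B_{r'}$ with $(r,r')=(1,30R)$ at each $z_i$, and with $(r,r')=(\lambda,10s)$ at each $y_j$. Irreducibility of the models and Rellich's theorem give
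$$\int_{B_r}|\phi|^2\le Cr^2\int_{B_r}|\nabla_A\phi|^2$$
for adjoint sections. This inequality persists if the connection is changed by at most $c/r$ in $C^0$. In particular, for large $k$ it also holds for adjoint-valued self-dual forms.

For a scalar function $f$,
$$\int_{B_{r'}}f^2\le C(r'/r)^4\Big(\int_{B_r}f^2+r^2\int_{B_{r'}}|\mathrm df|^2\Big).$$
To see this, integrate $\mathrm df$ along rays starting in $B_r\setminus B_{r/2}$, and use Cauchy–Schwarz with $\int_{r/2}^\infty t^{-3}\mathrm dt\le Cr^{-2}$.

Apply this to $f=|\phi|$ and use Kato's inequality. We get $\int_{B_{r'}}|\phi|^2\le Cr'^4r^{-2}\int_{B_{r'}}|\nabla_A\phi|^2$. The outer balls have bounded overlap, and $U\cup W=N$. Since $s^4\lambda^{-2}=s^{2/3}$, summation gives
$$R^{-4}\int_N|\phi|^2+s^{-2/3}\int_W|\phi|^2\le C\int_N|\nabla_A\phi|^2.\tag{5.3}$$
The same proof works on every covering, and for $A+a$ whenever $\sup\varrho|a|\le c$.

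*Step 6: a priori estimates.* Following Taubes [Ta2] and Donaldson [D1], we seek $A'=A+d_A^*\phi$ with $\phi$ self-dual. By the Weitzenböck formula, $F^+_{A'}=0$ takes the form
$$\nabla_A^*\nabla_A\phi=\mathcal Q(\phi):=-2F_A^+-\mathcal R\phi-F_A^+\cdot\phi-2(d_A^*\phi\wedge d_A^*\phi)^+,$$
where the dot is a fixed bilinear operation. For $|\phi|\le1$ and large $k$, we have $|\mathcal Q(\phi)|\le C(S+|\nabla_A\phi|^2)$.

Suppose that $\nabla_A^*\nabla_A\phi=\sigma\mathcal Q(\phi)$ with $\sigma\in[0,1]$ and $\sup|\phi|\le\tau$. We claim that
$$\sup|\phi|\le\tau/2,\qquad\sup\varrho|\nabla_A\phi|\le C\tau^{1/2}.\tag{5.4}$$

Fix $x$, and put $w=\exp(-c_1R^{-2}\operatorname{dist}(x,\cdot))$. Pair the equation with $w^2\phi$. For small $\tau$, the term $C\tau\int w^2|\nabla_A\phi|^2$ is absorbed, and we obtain
$$\int|\nabla_A(w\phi)|^2\le Cc_1^2R^{-4}\int w^2|\phi|^2+C\int w^2S|\phi|.$$
Take $c_1$ to be a small constant, and apply (5.3) to $w\phi$. This gives
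$$R^{-4}\int w^2|\phi|^2+s^{-2/3}\int_Ww^2|\phi|^2\le C\int w^2S|\phi|.$$
Young's inequality, applied separately on and off $W$, yields
$$R^{-4}\int w^2|\phi|^2\le C\big(R^4e^{-2R}+s^{2/3}\big)\int w^2 .$$
For large $k$, volume comparison gives $\int w^2\le CR^8$. Hence
$$\int_{B(x,1)}|\phi|^2\le m:=CR^{12}\big(R^4e^{-2R}+s^{2/3}\big).$$
We can make $m$ as small as we like by choosing $R$ large and then $s$ small.

For small $\tau$ we also have
$$\mathrm d^*\mathrm d|\phi|^2=2\langle\nabla_A^*\nabla_A\phi,\phi\rangle-2|\nabla_A\phi|^2\le C.$$
The mean value inequality gives $|\phi(x)|^2\le C(r^{-4}m+r^2)$ for $0<r\le1$. Taking $r=m^{1/6}$ and $m$ small enough proves the first half of (5.4).

Put $M=\sup\varrho|\nabla_A\phi|$, and let $0<\theta\le\frac12$. By (5.2), the interior gradient estimate holds on $B(x,\theta\varrho(x))$ with a uniform constant after rescaling. It gives
$$M\le C\big(\tau/\theta+\theta(1+M^2)\big).$$
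Take $\theta=\tau^{1/2}/(1+M)$. Then $M\le C\tau^{1/2}(1+M)$, which proves the second half of (5.4) for small $\tau$.

*Step 7: solving the equation.* By (5.3), $\nabla_A^*\nabla_A$ is invertible on $N$. The map $\mathcal T=(\nabla_A^*\nabla_A)^{-1}\mathcal Q$ is continuous and compact on $C^1$ sections. Solutions of $\phi=\sigma\mathcal T(\phi)$ are smooth. By (5.4), none lies on the boundary of the bounded open set
$$\{\sup|\phi|<\tau,\ \sup\varrho|\nabla_A\phi|<1\}.$$
Leray–Schauder degree gives a solution for $\sigma=1$.

Rescale $B(x,\varrho(x)/2)$ to unit size. By (5.2) and (5.4), interior $W^{2,p}$ and Schauder estimates bound $\phi$ uniformly in $C^3$ on a smaller ball. Interpolation with $|\phi|\le\tau$ gives $\varrho^2|\nabla_A^2\phi|\le C\tau^{1/3}$. Therefore
$$\varrho|A'-A|\le C\tau^{1/2},\qquad\varrho^2|F_{A'}-F_A|\le C\tau^{1/3}.$$
These constants do not depend on $R$ or $s$. So $\tau$ can be fixed at the outset with $C\tau^{1/2}\le c$ and $C\tau^{1/3}\le\varepsilon/2$. At the points in conclusion 2 we have $\varrho=1$. All three conclusions now follow from (5.2) and Step 5, with $K=C\max\{\lambda^{-2},R^4\}$. ∎

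## 6. Proof of Theorem C

A general four-manifold has no closed, almost ASD form of almost constant norm. The next lemma confines the failure of closedness to places where the form is very small.

**Lemma 6.1.** For every $\alpha>0$ there are a smooth function $h:N\to[0,1]$ and a smooth two-form $\omega$ such that
$$\operatorname{vol}\{h\ne1\}\le\alpha,\qquad|\omega^+|\le\alpha,\qquad\big||\omega|-h\big|\le\alpha,\qquad\mathrm d\omega=0\ \text{ on }\{h>0\}.$$

*Proof. Step 1: fading out near circles.* Let $\varpi$ be a closed two-form on $T^4=\mathbb R^4/\mathbb Z^4$. Let $r$ be the distance to one of the four coordinate circles through $0$. A two-form pulls back to zero on a circle. So the relative Poincaré lemma gives $\varpi=\mathrm d\vartheta$ near the circle, with $|\vartheta|\le Cr$.

Choose $q(r)\in[0,1]$ vanishing near $0$ and equal to $1$ outside a thin tube, with $|rq'(r)|$ as small as desired. A slowly varying function of $\log r$ will do. Replace $\varpi$ in the tube by $\mathrm d(q\vartheta)$. The new form is closed and arbitrarily $C^0$-close to $q\varpi$.

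Start with a constant unit ASD form $\omega_0$, and do this for the four circles in turn. For any $\alpha'>0$, we obtain a closed form $\omega_1$ and a function $h_1:T^4\to[0,1]$ with
$$|\omega_1-h_1\omega_0|\le\alpha',\qquad\operatorname{vol}\{h_1\neq1\}\le\alpha',$$
and with $h_1=0$ near the four circles. Regard both as periodic on $\mathbb R^4$.

*Step 2: pushing the sources into the tubes.* This is a form of the Federer–Fleming deformation. Let $\chi:\mathbb R^4\to[0,1]$ be smooth and compactly supported. For small $\ell$, put
$$\varpi=\chi(x)\,\omega_1(x/\ell),\qquad h=\chi(x)\,h_1(x/\ell),$$
where only the coefficients of $\omega_1$ are rescaled. Then $\mathrm d\varpi=\mathrm d\chi\wedge\omega_1(x/\ell)$ is bounded independently of $\ell$.

Choose a smooth $f:\mathbb R\to\mathbb R$ with $f(t+1)=f(t)+1$ and with $f'$ supported very close to $\mathbb Z$. Put
$$\Phi(x)=\ell\,\big(f(x_0/\ell),\dots,f(x_3/\ell)\big).$$
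The pull-back of a three-form by $\Phi$ vanishes unless at least three coordinates of $x/\ell$ are close to integers. So we can choose $f$, independently of $\ell$, such that every such pull-back vanishes on $\{h>0\}$.

Let $\mathcal H$ be the homotopy operator of the straight-line homotopy from the identity to $\Phi$. Put $\omega=\varpi+\mathcal H\,\mathrm d\varpi$. The homotopy formula gives $\mathrm d\omega=\Phi^*\mathrm d\varpi$, which vanishes on $\{h>0\}$.

The map $\Phi$ moves points by $O(\ell)$, and its derivative is bounded independently of $\ell$. Hence $|\omega-h\omega_0|\le\alpha'+O(\ell)$, and $\omega$ is supported within $O(\ell)$ of $\operatorname{supp}\chi$.

*Step 3: passing to $N$.* By Vitali's theorem, finitely many disjoint oriented coordinate balls cover all but an arbitrarily small volume of $N$, with the metric arbitrarily close to Euclidean on each. Apply Step 2 in each ball, with $\chi=1$ on almost all of it and with $\alpha'$ and then $\ell$ small. Extend $h$ and $\omega$ by zero. ∎

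*Proof of Theorem C.* Given a small $\varepsilon$, take $K$ and $\eta$ from Proposition 5.1, and put $\delta=1/K$. Apply Lemma 6.1 with $\alpha=\min\{\varepsilon,\eta\delta/2\}$. This order of choices is possible because $K$ and $\eta$ depend only on $\varepsilon$.

Choose a compact smooth domain $U\subset\{h>\delta/2\}$ whose interior contains $\{h\ge\delta\}$. Choose a smooth positive function $\mu$ with $\mu=h$ on $\{h\ge\delta/2\}$ and $\mu\le\delta$ elsewhere. In the conformal metric $\mu g$, norms of two-forms are divided by $\mu$. So $\omega|_U$ satisfies the hypotheses of Proposition 5.1 in this metric.

Let $A$ be the connection that the proposition gives for large $k$. It is ASD for $g$ by conformal invariance, and
$$|F_A|_g=k\mu\,|F_A|_{k\mu g}.$$
On $\{h<\delta\}$, conclusion 1 gives $|F_A|_g\le k\delta K=k$. For large $k$, conclusion 2 applies on all of $\{h\ge\delta\}$, and gives
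$$(1-\varepsilon)kh\le|F_A|_g\le(1+\varepsilon)kh .$$
Take $k=d/(1+2\varepsilon)$. Then $\max|F_A|_g<d$, and
$$\int_N|F_A|^2\ge\Big(\frac{1-\varepsilon}{1+2\varepsilon}\Big)^2d^2\,(\operatorname{vol}N-\varepsilon).$$
In the metric $g$, conclusion 3 reads $\int k^2\mu^2|u|^2\le K\int k\mu|\nabla_Au|^2$. Since $\mu\le1$, this gives
$$\int|\nabla_Au|^2\ge K^{-1}(\min\mu)^2\,k\int|u|^2$$
on every covering. As $\varepsilon$ is arbitrary, the theorem follows. ∎

## 7. Proof of Theorem A

Clearly $8\rho(\mathcal M_d)\le d^2\operatorname{vol}N/\pi^2$. For large $d$, the connection in Theorem C satisfies the hypothesis of Proposition 4.1, because its spectral gap $cd$ tends to infinity. Together with Theorem B, this gives, for every $\varepsilon>0$ and all large $d$,
$$(1-\varepsilon)\frac{\operatorname{vol}N}{\pi^2}d^2-\nu(N)\ \le\ \operatorname{mdim}(\mathcal M_d(X):\Gamma)\ \le\ \frac{\operatorname{vol}N}{\pi^2}d^2-\nu(N)+\beta(X).$$
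This proves the limit formula. For cylinders, take $N=(\mathbb R/\mathbb Z)\times Y$.

For Euclidean space, take $N=\mathbb R^4/\mathbb Z^4$, and write $m(d)=\operatorname{mdim}(\mathcal M_d(\mathbb R^4):\mathbb R^4)$. Pull-back by $x\mapsto nx$ identifies the $n\mathbb Z^4$-action on $\mathcal M_d$ with the $\mathbb Z^4$-action on $\mathcal M_{n^2d}$. Hence $m(n^2d)=n^4m(d)$, and
$$m(d)=\lim_{n\to\infty}n^{-4}m(n^2d)=\frac{d^2}{\pi^2}.\qquad∎$$
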